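\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\olog}{o(\log\tfrac1\delta)}

\begin{document}

\title[Projections of invariant measures]{Dimension of the projections of invariant measures for generic geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

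\begin{abstract}
In this paper, we consider measures invariant under the geodesic flow and their projections to the base manifold. On surfaces, the projection has the largest possible dimension by a theorem of Ledrappier and Lindenstrauss. However, this is known to fail on manifolds of dimension $n\geq3$. We show that the failure is exceptional. On every closed $n$-manifold there is an open and dense set of metrics for which every exact dimensional invariant measure $\mu$ projects to an exact dimensional measure of dimension $\min\{n,\dim\mu\}$. This covers all hyperbolic ergodic measures. The metrics are described by an explicit condition on Jacobi fields. We also obtain the same formula for invariant sets with equal Hausdorff and packing dimension.
\end{abstract}
\maketitle

\section{Introduction and Statements}

\subsection{Historical background.}
Let $(M,g)$ be a closed $C^\infty$ Riemannian manifold of dimension $n\geq2$, let $SM$ be its unit tangent bundle, and let $\Pi\colon SM\to M$ be the natural projection. A set or a Borel probability measure $\mu$ on $SM$ is called \emph{invariant} if the geodesic flow preserves it. Since $\Pi$ is Lipschitz, it cannot increase dimension. The problem studied here is to decide when
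\begin{equation}\label{eq:main}
\dim\Pi_*\mu=\min\{n,\dim\mu\}.
\end{equation}

In 2003, Ledrappier and Lindenstrauss \cite{LL}, motivated by quantum unique ergodicity, proved \eqref{eq:main} on surfaces. They also showed that in this case $\Pi_*\mu$ is absolutely continuous if $\dim\mu>2$. Hovila, J\"arvenp\"a\"a, J\"arvenp\"a\"a and Ledrappier \cite{HJJL} later found singular projections with $\dim\mu=2$. In 2005, J\"arvenp\"a\"a, J\"arvenp\"a\"a and Leikas \cite{JJL} explained the surface case by transversality, and showed that \eqref{eq:main} can fail for $n\geq3$. For instance, the Liouville measure of a closed totally geodesic surface has dimension $3$, and its projection has dimension $2$. Recently, Li \cite{Li} determined what remains true for all metrics: an invariant set of dimension $2j-1+\beta$, where $j\in\{1,\dots,n-1\}$ and $\beta\in[0,1]$, projects to a set of dimension at least $j+\beta$. This allows about half of the dimension to be lost. The counterexamples have very special geometry, which leaves the question whether \eqref{eq:main} holds for a generic metric.

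The projection of an invariant set is a union of geodesics, so this is a problem of curved Kakeya type. Bourgain \cite{Bou}, and Minicozzi and Sogge \cite{MS}, discovered that curves can compress more than lines. For an open dense set of H\"ormander phases in odd dimensions, Guo, Liu and Xi \cite{GLX} proved that curved Kakeya sets have dimension at least $\frac{n+1}2+d_n$ with some $d_n>0$. In October 2026, the Kakeya maximal conjecture for lines was proved in all dimensions by OpenAI \cite{OAI}. By the work of Nadjimzadah \cite{Nad}, this gives full dimension of curved Kakeya sets for a dense class of polynomial families, and he suggested that full dimension should be generic. He and Jian \cite{HJ} obtained it under Bourgain's condition, which for analytic metrics means constant curvature \cite{DGGZ}. These theorems concern families which contain a curve in every direction, or through every point of a set of positive measure. They do not yield \eqref{eq:main}, which is false already on a flat torus.

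After linearization, \eqref{eq:main} becomes a statement about a one-parameter family of projections from $\R^{2n-2}$ to $\R^{n-1}$. The restricted projection theorem of Gan, Guo and Wang \cite{GGW} treats the osculating spaces of a curve, and for $n\geq3$ our family is not of this form. The theorems of Orponen and Shmerkin \cite{OS} and of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} require local non-concentration near Schubert varieties, whereas a smooth curve in our Grassmannian is tangent to such a variety at each of its points. As far as we know, for $n\geq3$ no metric was known to satisfy \eqref{eq:main} for all of its exact dimensional invariant measures.

\subsection{Geodesic flows of generic metrics.}
For $v\in SM$, let $\gamma_v$ be the geodesic with $\gamma_v'(0)=v$. The Jacobi fields normal to $\gamma_v$ form a vector space of dimension $2n-2$. We call $v$ \emph{non-degenerate} if, for any $n-1$ linearly independent elements $J_1,\dots,J_{n-1}$ of this space, the function
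\[
t\mapsto\det\big(J_1(t),\dots,J_{n-1}(t)\big)
\]
does not vanish to infinite order at $t=0$. The determinant is taken in a parallel orthonormal frame of the normal bundle. On a surface, every vector is non-degenerate. For $n=3$, see Remark~\ref{rem:three}. Our result on the dimension is as follows.

\begin{theorem}\label{thm:main}
Let $\mu$ be an exact dimensional invariant measure on $SM$ such that $\mu$-almost every vector is non-degenerate. Then $\Pi_*\mu$ is exact dimensional and
\[
\dim\Pi_*\mu=\min\{n,\dim\mu\}.
\]
\end{theorem}

Our second result shows that, for a generic metric, the condition on the vectors holds for all measures at once.

\begin{theorem}\label{thm:generic}
On every closed manifold $M$, the set $\mathcal G$ of metrics for which every unit vector is non-degenerate is open and dense in the $C^\infty$ topology.
\end{theorem}

An ergodic invariant measure is \emph{hyperbolic} if its only zero Lyapunov exponent is the one in the flow direction. In negative curvature, every ergodic measure is hyperbolic. We write $d_s$ and $d_u$ for the dimensions of its conditional measures on the stable and unstable manifolds \cite{LY}.

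\begin{corollary}\label{cor:main}
Let $g\in\mathcal G$.
\begin{enumerate}
\item[(a)] For every hyperbolic ergodic measure $\mu$, the measure $\Pi_*\mu$ is exact dimensional, with dimension $\min\{n,1+d_s+d_u\}$.
\item[(b)] For every invariant Borel set $\Lambda\subset SM$ with $\dim_H\Lambda=\dim_P\Lambda$, we have $\dim_H\Pi(\Lambda)=\min\{n,\dim_H\Lambda\}$.
\end{enumerate}
\end{corollary}

We do not prove absolute continuity when $\dim\mu>n$, and we do not obtain \eqref{eq:main} for measures whose lower and upper local dimensions differ.

\subsection{Non-degenerate families of curves.}
Theorem~\ref{thm:main} is deduced from a local statement. Let $N\geq k\geq1$. We call a smooth map $p\colon[0,1]\times[0,1]^N\to\R^k$ \emph{non-degenerate} if, for every $x$ and every $N\times k$ matrix $Z$ of rank $k$, the function $t\mapsto\det(D_xp(t,x)Z)$ has no zero of infinite order.

\begin{theorem}\label{thm:curves}
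Let $p$ be non-degenerate, $s\in[0,N]$ and $\varepsilon>0$. There exists $\eta>0$ with the following property. Let $\nu$ be a probability measure on $[0,1]^N$ whose lower and upper local dimensions lie in $[s-\eta,s+\eta]$ almost everywhere. Then the image of $\mathrm{Leb}\times\nu$ under $(t,x)\mapsto(t,p(t,x))$ has Hausdorff dimension at least $1+\min\{k,s\}-\varepsilon$.
\end{theorem}

For the proof, we linearize and choose a configuration whose projections have the least possible entropy. At each time $t$, we take a largest subspace $U(t)$ along which the projection has full entropy. A priori, $U(t)$ is only measurable. We show that a non-zero second difference of $U$ would create a further direction of full entropy. Hence $U$ satisfies Cauchy's functional equation at small scales, and can be differentiated. Repeating this step gives a Taylor expansion of $U$, which we compare with the non-degeneracy condition.

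Several ingredients come from earlier work. Summing entropy over ranges of scales is the method of Hochman and Shmerkin \cite{HS}, and saturation along a subspace is a notion of Hochman \cite{Hoc}. Wu \cite{Wu} compared nearby projections by viewing one as a convolution of the other. Proving regularity of a field of planes is a central step in the sticky Kakeya theorem of Wang and Zahl \cite{WZ} in $\R^3$. The Kakeya maximal inequality is used once, in Lemma~\ref{lem:cover}, to pass from a sparse set of times to an interval.

\section{Preliminaries}

\subsection{Dimension concepts}
The \emph{lower} and \emph{upper local dimensions} of a measure $\nu$ at $x$ are the lower and upper limits of $\log\nu(B(x,r))/\log r$ as $r\to0$. The measure is \emph{exact dimensional} if both are almost everywhere equal to one constant, denoted by $\dim\nu$. We write $\dim_H$ and $\dim_P$ for Hausdorff and packing dimension. The number $\dim_H\nu=\inf\{\dim_HK:\nu(K)>0\}$ equals the essential infimum of the lower local dimension. If $\nu$ is carried by $K$, then its upper local dimension is almost everywhere at most $\dim_PK$; see \cite[Chapter~10]{Fal}. Finally, $N_\delta(K)$ is the least number of $\delta$-balls needed to cover $K$.

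\subsection{Information at small scales}
From now on, $\delta$ runs through a sequence tending to $0$. All random variables and events depend on the term of this sequence, and we extend the probability space whenever necessary. We write $\xi\lesssim\xi'$ if $\PP(\xi>\xi'+\varepsilon)\to0$ for every $\varepsilon>0$, and $\xi\approx\xi'$ if also $\xi'\lesssim\xi$. Such a relation holds \emph{on $G$} if it holds after the exceptional event is intersected with $G$. We write $Y=O^*(\delta^b)$ if $\PP(|Y|>\delta^{b-\varepsilon})\to0$ for every $\varepsilon>0$. For $Y\in\R^d$, let $[Y]_a$ be $Y$ rounded down to the lattice $\delta^a\Z^d$.

Let $A$ be a random variable with at most $\delta^{-O(1)}$ values, and let $B$ be arbitrary. We define
\[
\iota(A\mid B)=\frac{\log\PP(A\mid B)}{\log\delta},
\]
where $\PP(A\mid B)$ is the conditional probability of the observed value of $A$. Thus $\E\,\iota(A\mid B)=H(A\mid B)/\log\frac1\delta$, where $H$ is Shannon entropy. Mutual information is denoted by $I$. We use the following rules.
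\begin{enumerate}
\item[(I1)] $\iota(A,A'\mid B)=\iota(A\mid B)+\iota(A'\mid A,B)$.
\item[(I2)] $\iota(A\mid B,B')\lesssim\iota(A\mid B)$.
\item[(I3)] $\iota(A\mid B)\lesssim c$ on the event that $A$ lies in a given $B$-measurable set with at most $\delta^{-c-o(1)}$ elements.
\end{enumerate}
Rule (I2) is Markov's inequality for $\PP(A\mid B)/\PP(A\mid B,B')$, whose mean is at most $1$, and (I3) is a union bound. In both, an error larger than $\varepsilon$ has probability at most $\delta^{\varepsilon-o(1)}$. In particular, the variables $\iota$ are uniformly integrable. So a relation $\lesssim$ between sums of them improves to $\approx$ if the means differ by $o(1)$.

We say that $B$ \emph{determines} $A$ if $\iota(A\mid B)\approx0$. By (I1) and (I2), such an $A$ can be added to or removed from any conditioning which contains $B$. This applies to the indicator of any event. Hence we may change variables on events of probability $o(1)$, and we always arrange that a bound $O^*(\delta^b)$ holds surely, in the form $\delta^{b-o(1)}$. We need one more rule.
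\begin{enumerate}
\item[(I4)] If $I(A;B'\mid B)=\olog$ and $(A,B)$ determines $C$ and $C'$, then $\iota(C\mid C',B,B')\approx\iota(C\mid C',B)$.
\end{enumerate}
Indeed, $\iota(A\mid B,B')\approx\iota(A\mid B)$. Split both sides by (I1) into the contributions of $C'$, $C$ and $A$, and apply (I2) to each of the three terms.

\begin{definition}
Let $e$ be a $\Theta$-measurable unit vector, and write a random vector $Y$ as $\lambda e+Y^\perp$ with $Y^\perp\perp e$. We say that $Y$ is \emph{spread along $e$ in the window $(a,b)$ given $\Theta$} if
\[
\iota\big([\lambda]_b\mid[\lambda]_a,[Y^\perp]_b,\Theta\big)\approx b-a.
\]
We use the same phrase when this relation holds on an event $G$.
\end{definition}

The inequality $\lesssim$ always holds. So, by (I1)--(I3), being spread passes to smaller windows, and it survives when we drop a part of $\Theta$ which is not needed to define $e$.

\begin{lemma}\label{lem:image}
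Let $Y$ be spread along $e$ in $(a,b)$ given $\Theta$ on $G$. Let $Y'=TY+\Xi+O^*(\delta^b)$, where the matrix $T=O^*(1)$ and the vector $\Xi$ are $\Theta$-measurable, and let $0<c\leq b-a$. Then $Y'$ is spread along $Te/|Te|$ in $(b-c,b)$ given $\Theta$ on $G\cap\{|Te|\geq\delta^{b-a-c}\}$.
\end{lemma}

\begin{proof}
Write $|Te|=\delta^\theta$. Given $\Theta$ and $[Y^\perp]_b$, the vector $Y'-\lambda Te$ is known up to $O^*(\delta^b)$. Thus the component of $Y'$ orthogonal to $Te$ is determined at scale $\delta^b$. For the component along $Te$, the window $(b-c,b)$ corresponds to the window $(b-c-\theta,b-\theta)$ for $\lambda$, which lies in $(a,b+o(1))$. There $\lambda$ has full information. To allow for the randomness of $\theta$, approximate it by the points of an arbitrarily fine finite net.
\end{proof}

\subsection{Two lemmas on the time parameter}
For a function $F$ on $\R^l$, let $\mathcal K_\delta F(e)$ be the supremum of the averages of $|F|$ over tubes of length $1$, radius $\delta$ and direction $e$. The Kakeya maximal theorem \cite[Corollary~9.1]{OAI} states that, for every $l\geq2$ and $\eta>0$,
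\begin{equation}\label{eq:kakeya}
\|\mathcal K_\delta F\|_{L^l(S^{l-1})}\leq C_{l,\eta}\,\delta^{-\eta}\|F\|_{L^l(\R^l)}.
\end{equation}
See \cite{XW} for an exposition of \cite{OAI}. We combine \eqref{eq:kakeya} with Nadjimzadah's lifting of polynomial curves to lines \cite{Nad}, in the way it is used in \cite{HJ}.

\begin{lemma}\label{lem:cover}
For all $k,D,C_1\geq1$ and $\eta>0$ there is a constant $C$ such that the following holds for $\delta,\lambda\in(0,1)$. Let $K\subset\R^{1+k}$ be a union of $R$ cubes of side $\delta$. Let $\mathcal P$ be a set of polynomial maps $q\colon\R\to\R^k$ of degree at most $D$, with coefficients bounded by $C_1$, such that $\mathrm{Leb}\{t\in[0,1]:(t,q(t))\in K\}\geq\lambda$. Then
\[
N_\delta\{q(t_0):q\in\mathcal P\}\leq C\lambda^{-C}\delta^{1-\eta}R\quad\text{for every }t_0\in[0,1].
\]
\end{lemma}

\begin{proof}
Discard the times with $|t-t_0|<\lambda/4$, and apply the map $(t,z)\mapsto(y,y^Dz)$, where $y=\lambda/(4(t-t_0))$. We have $|y|\leq1$ and $\lambda/4\leq|dy/dt|\leq4/\lambda$. The graph of $q$ goes to the graph of a polynomial $\sum_{i=0}^Db_iy^i$ with bounded coefficients and $b_D=q(t_0)$. This graph meets the image of $K$ over a set of $y$ of measure at least $\lambda^2/8$. We may assume that $K$ lies in a bounded region. Then the $O(\delta)$-neighbourhood $K'$ of its image has volume $O(R(\delta/\lambda)^{k+1})$.

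Put $l=kD+1$. Let $K''$ be the set of $(y,z_1,\dots,z_D)$ in a large fixed ball of $\R^l$ for which $(y,\sum_iy^{i-1}z_i)\in K'$. Its volume obeys the same bound. Take $r_0=0$, $r_1,\dots,r_{D-1}\in[0,1]^k$ and $r_D\in B(b_D,\delta)$. On the line $z_i=b_{i-1}-r_{i-1}+yr_i$, the sum $\sum_iy^{i-1}z_i$ is within $\delta$ of $\sum_ib_iy^i$. Hence $\mathcal K_\delta1_{K''}\geq c\lambda^2$ on a set of directions of measure at least $c\,\delta^kN_\delta\{q(t_0):q\in\mathcal P\}$. Now apply \eqref{eq:kakeya}.
\end{proof}

The next lemma is a real version of the linearity test of Blum, Luby and Rubinfeld \cite{BLR}. In it, $F(y)$ denotes a sample from a law depending measurably on $y\in\R$. All these laws are supported in one bounded subset of a Euclidean space, and samples with different arguments are drawn independently.

\begin{lemma}\label{lem:cauchy}
Suppose that $\PP(|F(y+h)-F(y)-F(y'+h)+F(y')|>\theta)\leq\eta$, where $(y,y',h)$ is uniform in $[-4,4]^3$. Then, for $(y,\lambda)$ uniform in $[0,1]^2$,
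\[
\PP\big(|F(y+\lambda)-F(y)-\lambda(F(y+1)-F(y))|>22\theta\big)\leq C\eta,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Fix $h\in[0,1]$, and let $y,y'\in[0,2]$ and $h_1\in[0,1]$ be independent and uniform. The triples $(y,y',h_1)$ and $(y+h_1,y'+h_1,h-h_1)$ have bounded densities. We add the two corresponding relations, and then fix $y'$ and its samples. This gives a vector $\Delta(h)$, bounded uniformly in $h$, such that
\[
\PP\big(|F(y+h)-F(y)-\Delta(h)|>2\theta\big)=O(\eta).
\]
Three such events cannot cover the probability space. Comparing the increments between $y$, $y+h$ and $y+h+h'$, we therefore get $|\Delta(h+h')-\Delta(h)-\Delta(h')|\leq6\theta$ for \emph{all} $h,h'\geq0$ with $h+h'\leq1$.

Let $\Delta_0(h)=\Delta(h)-h\Delta(1)$ and $\kappa=\sup|\Delta_0|<\infty$. We have $2|\Delta_0(h)|\leq\kappa+6\theta$ for $h\leq\frac12$, and $|\Delta_0(h)|\leq|\Delta_0(1-h)|+6\theta$ for $h>\frac12$. Thus $\kappa\leq18\theta$, and the claim follows for each fixed $\lambda$.
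\end{proof}

\section{Dimension theory of non-degenerate families of linear projections}

Fix $N\geq k\geq1$, $s\in[0,N]$, an integer $m\geq1$ and $C_0>0$. Let $\mathcal F$ be the set of $C^{m+2}$ maps $\pi\colon[0,1]\to\R^{k\times N}$ whose derivatives of orders $0,\dots,m+2$ have operator norm at most $C_0$, and which satisfy
\begin{equation}\label{eq:nondeg}
\max_{0\leq i\leq m}\Big|\frac{d^i}{dt^i}\det\big(\pi(t)Z\big)\Big|\geq\frac1{C_0}
\end{equation}
for every $t$ and every $N\times k$ matrix $Z$ with orthonormal columns.

\begin{definition}
A \emph{configuration} consists of a sequence $\delta\to0$ and random variables $\cE$, $X$ and $t$ with the following properties. The \emph{environment} $\cE$ specifies a map $\pi\in\mathcal F$ and an interval $J\subset[0,1]$ with $|J|\geq\delta^{o(1)}$. Given $\cE$, the time $t$ is uniform on $J$ and independent of $X$. The point $X$ lies in $\delta\Z^N\cap[0,1)^N$, and
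\[
\iota([X]_a\mid\cE)\approx sa\quad\text{for every }a\in[0,1].
\]
We put $z=\pi(t)X$.
\end{definition}

In this section everything is conditioned on $\cE$, and we omit it from the notation. Our goal is the following.

\begin{proposition}\label{prop:linear}
Every configuration satisfies $\liminf\E\,\iota([z]_1\mid t)\geq\min\{k,s\}$.
\end{proposition}

We call a random variable $\Theta$ \emph{free} if $I(X;\Theta)=\olog$, and \emph{free beyond $a$} if $I(X;\Theta\mid[X]_a)=\olog$. By (I4), enlarging a free conditioning to another free one does not change the information of functions of $X$. Let $\Theta$ be free, and let $T=O^*(1)$ be a $\Theta$-measurable matrix with $N$ columns.
\begin{itemize}
\item $T$ is \emph{stationary} if $\iota([TX]_b\mid[TX]_a,\Theta)\approx\iota([TX]_b\mid[X]_a,\Theta)$ for all $0\leq a<b\leq1$.
\item $T$ is \emph{unsaturated} if the following holds. Whenever $TX$ is spread on $G$ along some vector in a window $(a,b)\subset(0,1)$, given a variable which contains $\Theta$ and is free beyond $a$, we have $\PP(G)\to0$.
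\end{itemize}

\subsection{Extremal configurations}
For $0\leq a<b\leq1$, the \emph{window $(a,b)$} of a configuration is the configuration with scale $\delta^{b-a}$, environment $(\cE,[X]_a)$ and point $[\delta^{-a}(X-[X]_a)]_{b-a}$.

Let $\rho$ be the infimum of $\liminf\E\,\iota([z]_1\mid t)$ over all configurations. A configuration is \emph{extremal} if $\E\,\iota([z]_1\mid t)\to\rho$. Let $U\subset\R^k$ be a random subspace, of random dimension $d$, and put $r=k-d$. Let $Q$ be a $U$-measurable $r\times k$ matrix with kernel $U$ and singular values comparable to $1$, and put $w=Qz$. We call $U$ \emph{saturated} if $(t,U)$ is free and
\begin{equation}\label{eq:sat}
\iota([z]_1\mid[w]_1,t,U)\approx d.
\end{equation}
The choice of $Q$ is irrelevant, and $U=\{0\}$ is always saturated. Let $d^*$ be the supremum of $\limsup\E\,d$ over all saturated subspaces of all extremal configurations. We call such a pair \emph{maximal} if $\E\,d\to d^*$.

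It is enough to check the definition of a configuration for rational $a$. So all the above definitions consist of countably many limit conditions, and a diagonal choice of terms shows that extremal configurations and maximal pairs exist.

\begin{lemma}\label{lem:maximal}
Every window of a maximal pair, with the same subspace $U$, is a maximal pair. Moreover, $Q\pi(t)$ is stationary and unsaturated.
\end{lemma}

\begin{proof}
We condition on $(t,U)$ throughout. By (I1) and (I2),
\[
\iota([z]_1)\gtrsim\iota([z]_a)+\iota([z]_b\mid[z]_a)+\iota([z]_1\mid[X]_b),
\qquad \iota([z]_b\mid[z]_a)\gtrsim\iota([z]_b\mid[X]_a).
\]
Apply the definition of $\rho$ to the windows $(0,a)$, $(a,b)$ and $(b,1)$, and take means. It follows that each window is extremal, and that $\iota([z]_b\mid[z]_a)\approx\iota([z]_b\mid[X]_a)$.

Let $u$ be the component of $z$ in $U$. By \eqref{eq:sat} and (I3), we have $\iota([u]_a\mid[w]_1)\approx ad$, and so $\iota([z]_a)\approx\iota([w]_a)+ad$ for every $a$. Hence
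\begin{equation}\label{eq:split}
\iota([w]_b\mid[w]_a)+(b-a)d\approx\iota([z]_b\mid[X]_a)\approx\iota([w]_b\mid[X]_a)+\iota([u]_b\mid[w]_b,[X]_a).
\end{equation}
Each term on the right is $\lesssim$ the corresponding term on the left, so they agree. Thus $Q\pi(t)$ is stationary, and $U$ is saturated in the window.

Now suppose that $w$ is spread along $e$ in $(a,b)$ given $\Theta$ on $G$, where $\Theta$ is free beyond $a$. We may include $1_G$ in $\Theta$. On $G$, \eqref{eq:split} and (I4) give
\begin{align*}
\iota([w^\perp]_b\mid[X]_a,\Theta)&\lesssim\iota([w^\perp]_b\mid[w]_a,\Theta)\approx\iota([w]_b\mid[w]_a,\Theta)-(b-a)\\
&\lesssim\iota([z]_b\mid[X]_a,\Theta)-(d+1)(b-a).
\end{align*}
Define $U^+=Q^{-1}(\R e)$ on $G$, and $U^+=U$ elsewhere. Then $U^+$ is saturated in the window $(a,b)$, and $\E\dim U^+=\E\,d+\PP(G)$. By maximality, $\PP(G)\to0$.
\end{proof}

We have to compare several times. A \emph{mark} is a random variable $F$ such that $(t,F)$ is free. Let $t_1,\dots,t_q$ be finitely many times, each uniform on $J$, which together are independent of $X$. Given $X$ and these times, we draw $F(t_1),\dots,F(t_q)$ independently, using for $F(t_i)$ the conditional law of $F$ given $X$ and $t=t_i$. Each triple $(X,t_i,F(t_i))$ then has the law of $(X,t,F)$. The collection of all the times and marks is free, because mutual information with $X$ is subadditive for variables which are independent given $X$. Times of the form $t+h$, where $h=O(\delta^{1/2})$ is independent of $t$, are reduced modulo $|J|$. This makes them uniform on $J$, and changes them only with probability $o(1)$.

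\begin{lemma}\label{lem:lip}
Consider a maximal pair, and let $0<\tau\leq1$. If $t_1-t_2=O^*(\delta^\tau)$, then the orthogonal projections onto $U(t_1)$ and $U(t_2)$ differ by $O^*(\delta^\tau)$.
\end{lemma}

\begin{proof}
We condition on both times and both marks, and use the index $i$ for objects at time $t_i$. If $U(t_2)\neq\{0\}$, let $e\in U(t_2)$ be a unit vector maximizing $|Q_1e|$. By \eqref{eq:sat}, $z_2$ is spread along $e$ in $(0,\tau)$. Since $w_1=Q_1z_2+O^*(\delta^\tau)$, Lemma~\ref{lem:image} shows that $w_1$ is spread in $(\tau-c,\tau)$ on $\{|Q_1e|\geq\delta^{\tau-c}\}$. By Lemma~\ref{lem:maximal}, the probability of this event tends to $0$ for every $c>0$. Now exchange the two times.
\end{proof}

This allows us to use a single chart for $U$. Divide $J$ into equal intervals of length comparable to $\delta^\tau$. Let $J'$ be the one containing $t$, and let $t_*$ be an independent uniform point of $J'$. By Lemma~\ref{lem:lip}, the projections onto $U(t)$ and $U(t_*)$ differ by at most $\frac12$ with probability $1-o(1)$. This remains true if $\tau\to0$ slowly enough. On the exceptional event, we replace $U(t)$ by $U(t_*)$. We add $(J',t_*,U(t_*))$ to the environment and replace $J$ by $J'$. By (I4), we still have a maximal pair. Finally, we rotate $\R^k$ so that $U(t_*)=\{0\}\times\R^d$.

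We call the resulting pair \emph{normalized}. In it, $d$ is specified by the environment, and we can write
\[
\pi(t)=\begin{pmatrix}A(t)\\B(t)\end{pmatrix},\qquad Q=(\mathrm{Id},f_0),\qquad w=(A(t)+f_0B(t))X,\qquad u=B(t)X,
\]
where $f_0$ is an $r\times d$ matrix with $|f_0|\leq1$. Empty matrices are allowed. Let $\Theta$ be free and contain $(t,f_0)$. By \eqref{eq:sat},
\begin{equation}\label{eq:u}
u\text{ is spread along every $\Theta$-measurable unit vector in $(0,1)$, given }(\Theta,[w]_1).
\end{equation}
In particular, Lemma~\ref{lem:image} gives the following for every $\Theta$-measurable matrix $T=O^*(1)$:
\begin{equation}\label{eq:unique}
\text{if $([w]_{1/2},\Theta)$ determines $[Tu]_{1/2}$, then }T=O^*(\delta^{1/2}).
\end{equation}

\subsection{Comparison of nearby projections}
The next two lemmas hold in any configuration. In the first, we condition on the differences of many copies in order to make sumsets small. This plays the role of the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[Section~2.6]{TV}.

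\begin{lemma}\label{lem:sum}
Let $\Theta$ be free. Let $T_1,\dots,T_4$ be stationary $\Theta$-measurable matrices with $T_i-T_1=O^*(\delta^{1/2})$, and put $\Phi=T_1+T_2-T_3-T_4$. Let $e$ and $G$ be $\Theta$-measurable. If $\Phi X$ is spread along $e$ in $(1-c,1)$ given $(\Theta,[T_1X]_{1/2})$ on $G$, then $T_1X$ is spread along $e$ in $(1-c,1)$ given $\Theta$ on $G$.
\end{lemma}

\begin{proof}
Put $Y=[X]_{1/2}$. We condition throughout on $\Theta$ and $[T_1Y]_{1/2}$. The latter variable and $[T_iX]_{1/2}$ determine each other, so stationarity says that
\begin{equation}\label{eq:indep}
I([T_iX]_1;Y)=\olog,\qquad i=1,\dots,4.
\end{equation}
Let $X_{i,l}$, where $1\leq i\leq4$ and $1\leq l\leq q$, be copies of $X$ given $Y$, conditionally independent of each other and of $X$. Put
\[
\zeta_{i,l}=[T_1X_{i,l}]_1,\qquad\zeta_i=\zeta_{i,1},\qquad\zeta=\zeta_1+\zeta_2-\zeta_3-\zeta_4,\qquad\cD=(\zeta_{i,l}-\zeta_i)_{i,l}.
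\]
The variables $\zeta_i$ are independent given $(Y,\cD)$. The number $h_q=H(\zeta_1\mid Y,\cD)$ is non-increasing in $q$ and is $O(\log\frac1\delta)$. Revealing $\zeta_i-\zeta_j$ joins two groups of $q$ copies into one group of $2q$ copies. Hence
\[
H(\zeta_i-\zeta_j\mid Y,\cD)=2h_q-h_{2q}\qquad(i\neq j).
\]
By the pigeonhole principle, we can choose $q=q(\delta)$ among the powers of two so that $h_q-h_{2q}=\olog$. We can also keep $q$ below any prescribed sequence tending to infinity. We take this sequence so slow that the errors in \eqref{eq:indep} and in the $O^*$ bounds remain negligible after multiplication by $q$.

Independent variables satisfy $H(V+V'+V'')-H(V+V')\leq H(V+V'')-H(V)$, by the inequality of Kaimanovich and Vershik \cite{KV}. We add $-\zeta_3$, $-\zeta_4$ and $\zeta_2$ to $\zeta_1$ in this order, using $V=\zeta_1$ in the second step and $V=-\zeta_3$ in the third. This gives $H(\zeta\mid Y,\cD)\leq h_q+3(h_q-h_{2q})$. On the other hand, conditioning on $\zeta_2,\zeta_3,\zeta_4$ shows that $\iota(\zeta\mid Y,\cD)\gtrsim\iota(\zeta_1\mid Y,\cD)$. Therefore
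\begin{equation}\label{eq:small}
\iota(\zeta\mid Y,\cD)\approx\iota(\zeta_1\mid Y,\cD).
\end{equation}

Now let $S=T_1X_{1,1}+T_2X_{2,1}-T_3X_{3,1}-T_4X_{4,1}$. All copies lie within $O(\delta^{1/2})$ of $Y$, so
\[
S=\zeta+\Phi X+O^*(\delta)=\zeta+\Phi Y+O^*(\delta),\qquad
\zeta_{i,l}-\zeta_i=T_iX_{i,l}-T_iX_{i,1}+O^*(\delta).
\]
Thus $(\zeta,\cD)$ is a function of the variables $[T_1X_{i,l}]_1$, while the variables $[T_iX_{i,l}]_1$ leave only $\delta^{-o(1)}$ possibilities for $([S]_1,\cD)$. By \eqref{eq:indep} and conditional independence,
\[
I(\zeta,\cD;X)=I(\zeta,\cD;Y)=\olog,\qquad I([S]_1,\cD;Y)=\olog.
\]
By the first estimate and (I4), $\Phi X$ is still spread on $G$ given $(\zeta,\cD)$. Hence $S$ is spread given $\cD$. By the second estimate, $S$ is spread given $(Y,\cD)$, and so is its translate $\zeta$.

Write $\kappa(y)=([\langle y,e\rangle]_{1-c},[y^\perp]_1)$. Conditioning on $\zeta_2,\zeta_3,\zeta_4$ and using \eqref{eq:small}, we get on $G$
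\[
\iota(\kappa(\zeta_1)\mid Y,\cD)\lesssim\iota(\kappa(\zeta)\mid Y,\cD)\approx\iota(\zeta\mid Y,\cD)-c\approx\iota(\zeta_1\mid Y,\cD)-c.
\]
So $\zeta_1$ is spread on $G$. We drop all conditioning except $\Theta$, and recall that $(X_{1,1},\Theta)$ has the law of $(X,\Theta)$.
\end{proof}

\begin{lemma}\label{lem:derivative}
Let $\Theta$ be free, and let $T,L=O^*(1)$ be $\Theta$-measurable, with $T$ unsaturated. Let $\lambda$ be uniform on $[0,1]$ and independent of $(X,\Theta)$. If $T+\lambda\delta^{1/2}L$ is stationary, then $([TX]_{1/2},\Theta)$ determines $[LX]_{1/2}$.
\end{lemma}

\beg{}in{proof}
We may replace $\lambda$ by $[\lambda]_{1/2}$. We condition throughout on $\Theta$ and $[TX]_{1/2}$. Put $\zeta=[TX]_1$, $v=[LX]_{1/2}$ and $S=[\zeta+\lambda\delta^{1/2}v]_1$. Stationarity gives $I(v;S,\lambda)=\olog$. Let $(\zeta',v')$ be a copy of $(\zeta,v)$ given $(S,\lambda)$, conditionally independent of $X$. Then
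\begin{equation}\label{eq:copy}
I(v';X,\lambda)=I(v';S,\lambda)=\olog.
\end{equation}
It follows that $(\Theta,v,v')$ is free beyond $\frac12$. It also follows that
\[
I(\lambda;\zeta,v,v')\leq I(\lambda;v'\mid X)=\olog.
\]
By the symmetry of the two copies, $\iota(\lambda\mid\zeta',v,v')\approx\frac12$. In other words, the scalar $\lambda\delta^{1/2}$ is spread in $(\frac12,1)$ given $(\zeta',v,v')$. We have
\[
TX=\zeta'+\lambda\delta^{1/2}(v'-v)+O(\delta).
\]
For $0<c<\frac12$, Lemma~\ref{lem:image} shows that $TX$ is spread in $(1-c,1)$ given $(\Theta,v,v')$ on the event $\{|v-v'|\geq\delta^{1/2-c}\}$. As $T$ is unsaturated, we conclude that $v-v'=O^*(\delta^{1/2})$. By \eqref{eq:copy}, $\iota(v')\approx\iota(v'\mid v)\approx0$. Since $v$ has the law of $v'$, this completes the proof.
\end{proof}

\subsection{Taylor expansion of the saturated subspace}
Consider a normalized pair. Write $A_i=A^{(i)}/i!$ and $B_i=B^{(i)}/i!$. For a tuple $f=(f_0,\dots,f_j)$ of $r\times d$ matrices, define
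\[
\Omega_i(t,f)=A_i(t)+\sum_{l=0}^if_lB_{i-l}(t),\qquad0\leq i\leq j.
\]
This is the coefficient of $h^i$ in $A(t+h)+(\sum_lf_lh^l)B(t+h)$. Let $\Omega(t,f)$ be the matrix obtained by stacking $\Omega_0,\dots,\Omega_j$. Note that $\Omega_0X=w$. We consider the following statement.
\begin{itemize}
\item[$(\mathrm H_j)$] There are a normalized pair and a mark $f=(f_0,\dots,f_j)=O^*(1)$, extending $f_0$, such that $([w]_a,t,f)$ determines $[\Omega X]_a$ for every $a\in[0,1]$.
\end{itemize}
Clearly, $(\mathrm H_0)$ holds, and truncating a mark as in $(\mathrm H_j)$ gives one as in $(\mathrm H_l)$ for $l<j$.

\begin{lemma}\label{lem:omega}
Under $(\mathrm H_j)$, the matrix $\Omega$ is stationary and unsaturated.
\end{lemma}

\begin{proof}
Put $\omega=\Omega X$. Since $[\omega]_a$ and $[w]_a$ determine each other, stationarity follows from Lemma~\ref{lem:maximal}. Suppose that $\omega$ is spread along $e$ in $(a,b)$ on $G$. Let $e_0$ be the first block of $e$, and let $c=(b-a)/2$. On $G\cap\{|e_0|\geq\delta^c\}$, the vector $w$ is spread in $(b-c,b)$ by Lemma~\ref{lem:image}, so this event has probability $o(1)$. On $\{|e_0|<\delta^c\}$, the variables $[\langle\omega,e\rangle]_a$ and $[\omega^\perp]_{a+c}$ determine $[w]_{a+c}$, and hence $[\omega]_{a+c}$. This is incompatible with being spread in $(a,a+c)$.
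\end{proof}

\begin{lemma}\label{lem:step}
For $0\leq j<m$, $(\mathrm H_j)$ implies $(\mathrm H_{j+1})$.
\end{lemma}

\begin{proof}
We always condition on the free collection of the times and marks in use.

\emph{Step 1: $f$ is Lipschitz.} Let $t'-t=O(\delta^{1/2})$. We claim that
\begin{equation}\label{eq:lipf}
f(t')-f(t)=O^*(\delta^{1/2}).
\end{equation}
For $f_0$, this is Lemma~\ref{lem:lip}. If it holds for $f_0,\dots,f_{l-1}$, then
\[
\Omega_l(t',f(t'))X-\Omega_l(t,f(t))X=(f_l(t')-f_l(t))u+O^*(\delta^{1/2}).
\]
The values of $w$ at the two times differ by $O^*(\delta^{1/2})$. So $[w]_{1/2}$ determines both terms on the left at scale $\delta^{1/2}$, and \eqref{eq:unique} gives the claim for $f_l$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
\Omega(t',f(t'))=\Omega(t,f(t))+D\Omega(t,f(t))\big(t'-t,\,f(t')-f(t)\big)+O^*(\delta).
\end{equation}

\emph{Step 2: $f$ is additive.} Let $t_1,\dots,t_4$ be within $O(\delta^{1/2})$ of each other, with $t_1+t_2=t_3+t_4$. We claim that
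\[
\phi_l:=f_l(t_1)+f_l(t_2)-f_l(t_3)-f_l(t_4)=O^*(\delta),\qquad0\leq l\leq j.
\]
Assume this for the indices below $l$. Let $T_i$ be the stack of $\Omega_0,\dots,\Omega_l$ at $(t_i,f(t_i))$, and let $u=B(t_1)X$. By \eqref{eq:taylor},
\[
(T_1+T_2-T_3-T_4)X=(0,\dots,0,\phi_lu)+O^*(\delta).
\]
By \eqref{eq:u} and Lemma~\ref{lem:image}, this vector is spread in $(1-c,1)$ given $[T_1X]_{1/2}$ on the event $G=\{|\phi_l|\geq\delta^{1-c}\}$. Lemma~\ref{lem:sum} applies by \eqref{eq:lipf} and Lemma~\ref{lem:omega}, and shows that $T_1X$ is spread on $G$. Since $T_1$ is unsaturated, $\PP(G)\to0$ for every $c>0$.

\emph{Step 3: differentiation.} We apply Lemma~\ref{lem:cauchy} to $F(y)=f(t+y\delta^{1/2})$, conditionally on $(\cE,X,t)$, and then average. Afterwards, we rename $t+y\delta^{1/2}$ as $t$. Put $g=(g_0,\dots,g_j)=\delta^{-1/2}(f(t+\delta^{1/2})-f(t))$, so that $g=O^*(1)$. For an independent uniform $\lambda\in[0,1]$, we obtain
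\[
f(t+\lambda\delta^{1/2})=f(t)+\lambda\delta^{1/2}g+O^*(\delta).
\]
Let $L=D\Omega(t,f(t))(1,g)$. By \eqref{eq:taylor}, the matrix $\Omega+\lambda\delta^{1/2}L$ agrees up to $O^*(\delta)$ with the matrix $\Omega$ at time $t+\lambda\delta^{1/2}$. Hence it is stationary. By Lemma~\ref{lem:derivative}, $[w]_{1/2}$ determines $[LX]_{1/2}$. For $a\leq\frac12$, stationarity gives $I([X]_a;[w]_{1/2}\mid[w]_a)=\olog$. Thus, by (I4),
\begin{equation}\label{eq:det}
[w]_a\text{ determines }[LX]_a\text{ for every }a\leq\tfrac12.
\end{equation}

\emph{Step 4: the next coefficient.} Define $f_{j+1}=g_j/(j+1)$. The $i$-th block of $L$ is
\[
L_i=(i+1)A_{i+1}+\sum_{l=0}^i\big((i-l+1)f_lB_{i-l+1}+g_lB_{i-l}\big),
\]
and therefore
\begin{equation}\label{eq:blocks}
L_i-(i+1)\Omega_{i+1}=\sum_{l=0}^i\big(g_l-(l+1)f_{l+1}\big)B_{i-l},\qquad0\leq i\leq j.
\end{equation}
For $i<j$, the left side applied to $X$ is determined at scale $\delta^{1/2}$ by $[w]_{1/2}$. By induction on $i$ and \eqref{eq:unique}, we get $g_i-(i+1)f_{i+1}=O^*(\delta^{1/2})$. Then \eqref{eq:blocks} with $i=j$ reads $(j+1)\Omega_{j+1}=L_j+O^*(\delta^{1/2})$. By \eqref{eq:det}, $[w]_a$ determines $[\Omega_{j+1}X]_a$ for $a\leq\frac12$. By (I4), we need to keep only $(t,f_0,\dots,f_{j+1})$ in the conditioning. So $(\mathrm H_{j+1})$ holds in the window $(0,\frac12)$, which is a normalized pair by Lemma~\ref{lem:maximal}.
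\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
By Lemma~\ref{lem:step}, we may take a pair as in $(\mathrm H_m)$. We condition on $(t,f)$, and recall that $\iota([z]_1)\approx\iota([w]_1)+d$. On $\{d=k\}$, this is $\approx k$.

On $\{d<k\}$, let $\sigma^2$ be the $(d+1)$-th smallest eigenvalue of $\Omega^T\Omega$. Choose an $N\times k$ matrix $Z$ with orthonormal columns whose first $d+1$ columns are eigenvectors for the $d+1$ smallest eigenvalues. The matrix
\[
\begin{pmatrix}\mathrm{Id}&\sum_{l=0}^mf_lh^l\\0&\mathrm{Id}\end{pmatrix}\pi(t+h)Z
\]
has determinant $\det(\pi(t+h)Z)$. Its Taylor coefficients in $h$ up to order $m$ are $O^*(1)$, and those of its upper left $r\times(d+1)$ block are at most $\sigma$. Since $r+d+1>k$, every term of the determinant contains an entry of this block. Now \eqref{eq:nondeg} gives $\sigma^{-1}=O^*(1)$. Hence $[\Omega X]_1$ leaves at most $\delta^{-d-o(1)}$ possibilities for $X$, and
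\[
s\approx\iota(X)\lesssim\iota([\Omega X]_1)+d\approx\iota([w]_1)+d\approx\iota([z]_1).
\]
Taking means, we get $\rho\geq\min\{k,s\}$.
\end{proof}

\section{Hausdorff dimension of the projected measures}

In this section, we prove Theorem~\ref{thm:curves}, Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\subsection{Families of curves}
\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Put $\sigma=\min\{k,s\}-\varepsilon$, and suppose that the statement fails for $\eta=1/D$, for every integer $D\geq1$. For each $D$, we construct one term of a sequence.

There are a measure $\nu$ as in the statement and a Borel set of dimension less than $1+\sigma$ which has positive image measure. By Egorov's theorem, this set still has positive image measure after we restrict $\nu$ to a compact set $G$ such that, for some $r_0>0$,
\begin{equation}\label{eq:reg}
r^{s+2/D}\leq\nu(B(x,r))\leq r^{s-2/D}\quad\text{for }x\in G,\ r\leq r_0.
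\end{equation}
Cover the set efficiently by dyadic cubes, and sort them by size. Since $\sum_jj^{-2}<\infty$, there are arbitrarily small $\delta$ and unions $K$ of at most $\delta^{-1-\sigma}$ cubes of side $\delta$ such that
\[
(\mathrm{Leb}\times\nu)\{(t,x):x\in G,\ (t,p(t,x))\in K\}\geq2\lambda,\qquad\lambda=(\log\tfrac1\delta)^{-2}.
\]
Divide $[0,1]$ into $\lceil\delta^{-1/(D+1)}\rceil$ equal intervals. For one of them, say $J$, the set
\[
E=\big\{x\in G:\mathrm{Leb}\{t\in J:(t,p(t,x))\in K\}\geq\lambda|J|\big\}
\]
satisfies $\nu(E)\geq\lambda$. Rescale $J$ to $[0,1]$. Each curve $p(\cdot,x)$ is then within $O_D(\delta)$ of its Taylor polynomial of degree $D$. The corresponding neighbourhood of the rescaled set $K$ is covered by $O_D(\delta^{-1-\sigma}/|J|)$ cubes of side $\delta$. If $\delta$ is small enough, Lemma~\ref{lem:cover} gives
\begin{equation}\label{eq:every}
N_\delta\{p(t,x):x\in E\}\leq\delta^{-\sigma-3/D}\quad\text{for every }t\in J.
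\end{equation}
We fix such a $\delta=\delta_D$, with $\delta^{1/D}\leq\min\{r_0/N,\lambda,1/D\}$.

Let $X$ have law $\nu|_E/\nu(E)$, and let $t$ be independent and uniform on $J$. As $D\to\infty$, we have $|J|=\delta^{o(1)}$. For fixed $a\in(0,1]$, \eqref{eq:reg} shows that $[X]_a$ takes at most $\delta^{-sa-o(1)}$ values, each with probability at most $\delta^{sa-o(1)}$. Thus $\iota([X]_a)\approx sa$.

By compactness, there are $m$ and $C_0$ such that all the maps $D_xp(\cdot,x)$ belong to $\mathcal F$. Fix an integer $L\geq2$, and let $a=i/L$ and $b=(i+1)/L$, where $1\leq i<L$. Since $b\leq2a$,
\[
p(t,X)=p(t,[X]_a)+D_xp(t,[X]_a)(X-[X]_a)+O(\delta^b).
\]
We apply Proposition~\ref{prop:linear} with scale $\delta^{b-a}$, environment $[X]_a$, map $D_xp(\cdot,[X]_a)$ and point $[\delta^{-a}(X-[X]_a)]_{b-a}$. Writing $P=p(t,X)$, we get
\[
\liminf\E\,\iota([P]_b\mid[P]_a,t)\geq\liminf\E\,\iota([P]_b\mid[X]_a,t)\geq\frac{\min\{k,s\}}L.
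\]
Summing over $i$ and comparing with \eqref{eq:every} gives $\sigma\geq(1-\frac1L)\min\{k,s\}$. This is false for large $L$.
\end{proof}

\subsection{Invariant measures and sets}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $k=n-1$ and $N=2k$. In the definition of a non-degenerate vector, it is enough to consider Jacobi fields with orthonormal initial data. By compactness, the order of vanishing is then bounded, and the set of non-degenerate vectors is open.

Near the base point of such a vector, choose coordinates $(t,z)\in\R\times\R^k$ in which its geodesic is transversal to the hyperplanes $t=\mathrm{const}$. The nearby geodesics are graphs $z=p(t,x)$, where $x\in\R^N$ records the initial position and slope. After rescaling, $(t,x)\in[0,1]\times[0,1]^N$ are coordinates on a flow box of non-degenerate vectors, and $\Pi(t,x)=(t,p(t,x))$.

For $\xi\in\R^N$, the normal component of the variation field $(0,D_xp(t,x)\xi)$ is a Jacobi field. In a parallel frame, it equals $\Gamma(t,x)D_xp(t,x)\xi$, where $\Gamma$ is a smooth invertible matrix. It vanishes identically only if $\xi=0$. Hence $p$ is non-degenerate.

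By invariance, the restriction of $\mu$ to the box has a smooth positive density with respect to a product $\mathrm{Leb}\times\nu$. So $\nu$, if non-zero, is exact dimensional with dimension $\dim\mu-1$. Countably many boxes cover $\mu$-almost all of $SM$, and Theorem~\ref{thm:curves} gives $\dim_H\Pi_*\mu\geq\min\{n,\dim\mu\}$. On the other hand, the upper local dimension of $\Pi_*\mu$ is almost everywhere at most $n$, and it is at most $\dim\mu$ because $\Pi$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) We need to know that $\mu$ is exact dimensional with dimension $1+d_s+d_u$. This is the flow version of the theorem of Barreira, Pesin and Schmeling \cite{BPS}. Since that theorem is stated for diffeomorphisms, we include an argument.

Choose an ergodic time-$T$ map of the flow. By \cite[Theorem~F]{LY}, the upper local dimension of $\mu$ is at most $1+d_s+d_u$. Let $\xi_1,\xi_2,\xi_3$ be measurable partitions into bounded pieces of stable manifolds, unstable manifolds and orbits, subordinate to these foliations. Their conditional measures are exact dimensional, with dimensions $(d_1,d_2,d_3)=(d_s,d_u,1)$; see \cite{LY}. On a Pesin set $G$, the three directions are uniformly transversal and $\theta$-H\"older for some $\theta>0$, and the local manifolds have uniformly bounded $C^{1+\theta}$ geometry \cite{BP}.

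Let $X$ have law $\mu$, work in a chart, and let $0<a<b\leq(1+\theta)a$. In each cube of side $\delta^a$ which meets $G$, choose affine coordinates $(y_1,y_2,y_3)$ along the splitting at one point of $G$. If $X\in G$ and $\delta$ is small, then the coordinates $y_j$ with $j\neq i$ vary by $O(\delta^b)$ on the part of $\xi_i(X)$ inside the cube. So, on $G$,
\[
\iota([X]_b\mid[X]_a)\gtrsim\sum_i\iota\big([y_i]_b\mid[X]_a,([y_j]_b)_{j\neq i}\big)\gtrsim\sum_i\iota([X]_b\mid[X]_a,\xi_i)\approx(b-a)\sum_id_i.
\]
Along $\delta=2^{-l}$, the error probabilities in (I2) and (I3) are summable, so these relations hold almost surely. Sum over windows covering $(a_0,1)$, let $a_0\to0$, and exhaust the space by Pesin sets. This gives the matching lower bound, and Theorem~\ref{thm:main} applies.

(b) Put $s=\dim_H\Lambda-1$, and cover $SM$ by finitely many flow boxes as above. In one of them, $\Lambda=[0,1]\times\Lambda_0$ with $\dim_H\Lambda_0=\dim_P\Lambda_0=s$. For every $\eta>0$, Frostman's lemma gives a measure on $\Lambda_0$ with lower local dimension at least $s-\eta$. Its upper local dimension is almost everywhere at most $s$. Theorem~\ref{thm:curves} now gives the lower bound for $\dim_H\Pi(\Lambda)$. The upper bound is trivial.
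\end{proof}

\section{Generic metrics}

Put $k=n-1$. Let $\cS$ be the space of symmetric $k\times k$ matrices, and let $\mathcal V$ be the algebraic set of $2k\times k$ matrices with orthonormal columns. In a parallel frame, the Jacobi equation is $J''+R(t)J=0$ with $R(t)\in\cS$. For $Z\in\mathcal V$, let $J$ be the $k\times k$ solution whose initial data $(J(0),J'(0))$ are the two blocks of $Z$. Define
\[
\Sigma_m=\big\{(Z,R(0),\dots,R^{(m)}(0))\in\mathcal V\times\cS^{m+1}:\det J(t)=O(t^{m+1})\big\}.
\]
This is a real algebraic set, since the first $m$ derivatives of $\det J$ at $0$ are polynomials in the listed variables.

\subsection{The codimension of the degenerate jets}
\begin{lemma}\label{lem:extend}
For every $Z\in\mathcal V$ and every finite jet at $0$, there is a polynomial $R\colon\R\to\cS$ with this jet such that $\det J\not\equiv0$.
\end{lemma}

\begin{proof}
First, every $k$-dimensional subspace $F$ of the symplectic space $\R^{2k}$ has a Lagrangian complement. To see this, write $F=F_0\oplus F_1$, where $F_0$ is the radical of $F$. There is a symplectically orthogonal decomposition $\R^{2k}=(F_0\oplus F_0')\oplus F_1\oplus F_2$, in which $F_0'$ is isotropic and dual to $F_0$. Counting dimensions gives $\dim F_2=\dim F_1$. The sum of $F_0'$ and the graph of an anti-symplectic isomorphism $F_1\to F_2$ is the required complement. The Lagrangian complements of $F$ form an open set, so one of them is a graph $\{(y,Sy):y\in\R^k\}$ with $S\in\cS$.

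Let $F$ be the image of the column space of $Z$ under the time-one map of the equation $y''=0$. Let $R$ be $S+\mathrm{Id}$ times the Dirac mass at time $1$. A solution with data $(y,y')$ just before time $1$ takes the value $y'-Sy$ at time $2$. Hence $\det J(2)\neq0$. This persists if we replace the Dirac mass by a narrow bump function. Finally, $J(2)$ depends continuously on $R\in L^1[0,2]$, and the polynomials with a prescribed jet at $0$ are dense in $L^1[0,2]$.
\end{proof}

The next step is Tougeron's argument for infinite codimension \cite{Tou}.

\begin{lemma}\label{lem:codim}
The codimension of $\Sigma_m$ in $\mathcal V\times\cS^{m+1}$ tends to infinity.
\end{lemma}

\begin{proof}
For $m'>m$, we have $\Sigma_{m'}\subset\Sigma_m\times\cS^{m'-m}$. Let $C$ be one of the finitely many irreducible components of $\Sigma_m$, and apply Lemma~\ref{lem:extend} to a point of $C$. The resulting function $\det J$ is analytic, so it has finite order at $0$. Thus, for all large $m'$, the irreducible set $C\times\cS^{m'-m}$ is not contained in $\Sigma_{m'}$, and its intersection with $\Sigma_{m'}$ has smaller dimension. So the codimension of $\Sigma_{m'}$ exceeds that of $\Sigma_m$.
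\end{proof}

\subsection{Openness and density}
\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $g\in\mathcal G$. By compactness, there is an $m$ such that $\max_{i\leq m}|(\det J)^{(i)}(0)|$ is bounded away from zero over all orthonormal frames of $M$ and all $Z\in\mathcal V$. This condition is open in the $C^{m+2}$ topology. Hence $\mathcal G$ is open.

By Lemma~\ref{lem:codim}, we can choose $m$ such that the projection $\mathcal B$ of $\Sigma_m$ to $\cS^{m+1}$ has codimension greater than $n+\dim O(n)$. Fix a chart. Let $\mathcal J$ be the space of $(m+2)$-jets of metrics at a point, and let $\mathcal J'$ be the space of such jets together with an orthonormal frame $(v,e_1,\dots,e_k)$. Taking the $m$-jet of $R(t)$ along $\gamma_v$ defines a rational map $\mathcal J'\to\cS^{m+1}$.

This map is a submersion. Indeed, as in \cite{KT}, take Fermi coordinates $(t,y)$ along $\gamma_v$, and replace $g$ by $g-\langle S(t)y,y\rangle\,dt^2$. The geodesic and the parallel frame do not change, while $R(t)$ becomes $R(t)+S(t)$.

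So the preimage of $\mathcal B$ has codimension greater than $n+\dim O(n)$ in $\mathcal J'$. Its projection to $\mathcal J$ is semialgebraic, and thus is a finite union of submanifolds of codimension greater than $n$. By Thom's transversality theorem, applied in finitely many charts, the metrics whose jets avoid this set at every point form a residual set. All of them belong to $\mathcal G$.
\end{proof}

\begin{remark}\label{rem:three}
If $n=3$, then $v$ is degenerate if and only if the matrices $R^{(i)}(0)$, $i\geq0$, have a common eigenvector. To see this, work with formal power series at $t=0$. If $\det(J_1,J_2)=0$, then $J_i=a_ie$, where $e$ is a formal unit vector. The component of the Jacobi equation orthogonal to $e$ is $2a_i'e'+a_i(e''+Re)^\perp=0$. If $J_1$ and $J_2$ are independent, then $a_1a_2'-a_2a_1'\neq0$, and so $e'=0$ and $(Re)^\perp=0$. Conversely, if $e$ is a common eigenvector, then the Jacobi fields with initial data $(e,0)$ and $(0,e)$ are formally parallel to $e$. Thus, on a three-manifold, the only obstruction is an infinitesimal form of a totally geodesic surface.
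\end{remark}

\end{document}
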